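\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\D}{\nabla}
\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[Surfaces with square integrable mean curvature]{Regularity of conformal maps and varifolds with square integrable mean curvature}
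\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that non-constant solutions of two-dimensional elliptic systems with an antisymmetric $L^2$ potential and holomorphic Hopf differential are locally in $W^{2,2}\cap W^{1,\infty}$ and have isolated critical points. This settles a conjecture of Lamm and Sharp. We then obtain regularity theorems for two-dimensional varifolds with normal mean curvature in $L^2$ whose multiplicity is bounded below, but is not assumed to be an integer or close to one. If such a varifold is parametrised in the sense of Pigati and Rivi\`ere, or if its support is a topological surface, then its multiplicity is locally constant and it is a branched $W^{2,2}$-conformal immersion.
\end{abstract}

\maketitle

\section{Introduction}
A conformally parametrised surface $u:B_1\subset\R^2\to\R^n$ with mean curvature vector $H$ satisfies
\begin{equation}\label{H}
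\Delta u=H|\D u|^2,\qquad H\cdot\D u=0.
\end{equation}
The natural finiteness assumptions are that the area $\frac12\int|\D u|^2$ and the Willmore energy $\frac12\int|H|^2|\D u|^2$ be finite. Then \eqref{H} is an instance of the system
\begin{equation}\label{omega}
-\Delta u=\Omega\cdot\D u,\qquad \Omega\in L^2(B_1,so(n)\otimes\textstyle\bigwedge^1\R^2),
\end{equation}
whose $W^{1,2}$ solutions were shown to be continuous by Rivi\`ere \cite{Riv1}. Sharp and Topping \cite{ST} proved that they lie in $W^{2,p}_{loc}$ for all $p<2$. In general this cannot be improved \cite{Sh1}.

Lamm and Sharp \cite{LS} found that control of the Hopf differential
\[
\phi=|u_x|^2-|u_y|^2-2i\,u_x\cdot u_y
\]
leads to a $W^{2,1}$-estimate for \eqref{omega} which survives bubbling. This gave the two-dimensional case of Rivi\`ere's conjecture on harmonic maps. For stationary harmonic maps in higher dimensions, the energy identity is now a theorem of Naber and Valtorta \cite{NV}, and the $W^{2,1}$-estimate is obtained in the recent preprints \cite{W1,W2}. The question in \cite{LS} about data in the Hardy space is treated in \cite{KQS}.

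We start from the \emph{conjecture of Lamm and Sharp} \cite[Section 2]{LS}: a solution of \eqref{omega} with $\phi=0$ belongs to $W^{2,2}\cap W^{1,\infty}$. They also ask whether the zeros of $\D u$ are isolated, and whether every weakly conformal solution of \eqref{H} with finite Willmore energy is a branched immersion \cite[Section 6]{LS}. Our first theorem proves the conjecture, as an interior statement, and answers both questions affirmatively. It is enough that $\phi$ be holomorphic. The theory of Toro \cite{Toro}, M\"uller and \v{S}ver\'ak \cite{MS}, H\'elein \cite{Helein} and Kuwert and Li \cite{KL} starts from an immersion whose whole second fundamental form is in $L^2$. Here both properties are conclusions, up to isolated branch points.

Surfaces produced by variational methods often satisfy less than \eqref{H}. They carry an unknown multiplicity, and their first variation is known only for deformations of the ambient space. For two-dimensional varifolds Allard's theorem \cite{Allard} requires $H\in L^p$ with $p>2$, and density close to one. Bi and Zhou \cite{BZ} reached the critical exponent $p=2$, still for density close to one. At higher multiplicity there are integral varifolds with bounded mean curvature whose singular set has positive measure \cite[6.1]{Brakke}.

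Rivi\`ere \cite{Riv2} and Pigati and Rivi\`ere \cite{PR} showed that a parametrisation can replace the density assumption. Suppose that a weakly conformal map, together with an integer multiplicity, defines a varifold which is stationary in a closed manifold, locally in the domain. Then the map is a smooth branched minimal immersion and the multiplicity is constant. This is the regularity theorem behind the viscosity approach to min-max theory \cite{PR2}. The case of real multiplicities is left open in \cite{PR}, even for weakly conformal solutions of $\dv(\theta\D u)=0$.

Our main results extend this theory to mean curvature in $L^2$ and to real multiplicities, with proofs that do not rely on \cite{Riv2,PR}. They lead to a statement in which no parametrisation is given. \emph{If the support of an integral $2$-varifold with mean curvature in $L^2$ is a topological surface, then it is a $W^{2,2}$-conformally parametrised surface with isolated branch points and locally constant multiplicity.}

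There are three main observations. First, holomorphicity of $\phi$ makes $\db\de u$ Hermitian orthogonal to $\de u$. We show that the complex line spanned by $\de u$ is a map of finite energy, and the orthogonality turns the equation for $\log|\de u|$ into one of Wente type. Secondly, a theorem on the sign of the Jacobian of $\theta$-harmonic maps \cite{AN,BMN} prevents the surface from folding and gives a Caccioppoli inequality relative to every affine map. Near a plane, the gradient of the mollified multiplicity is then quadratic in the excess, and this forces it to vanish in the limit. Thirdly, quadratic area growth implies that localised ambient variations approximate all variations of the map.

In section 2 we state the results. Section 3 contains the analysis of a critical $\db$-problem and the basic estimates for the equation with multiplicity. We prove the conjecture of Lamm and Sharp in section 4, the constancy of the multiplicity in section 5, and the theorems on varifolds in section 6.

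\section{Results}
We write $B_r(z)$ for discs in $\R^2=\C$ and $\B_r(p)$ for balls in $\R^n$. We put $\de=\frac12(\de_x-i\de_y)$, so that $\phi=4\,\de u\cdot\de u$. A map is weakly conformal if $\phi=0$ almost everywhere.

\begin{theorem}\label{main}
Let $u\in W^{1,2}(B_1,\R^n)$ be a non-constant solution of \eqref{omega} whose Hopf differential is holomorphic. Then $u\in W^{2,2}_{loc}\cap W^{1,\infty}_{loc}(B_1)$. Near each $z_0\in B_1$ we have
\begin{equation}\label{factor}
|\D u|=|z-z_0|^{k}e^{w},\qquad k=k(z_0)\in\{0,1,2,\dots\},\quad w\in C^0\cap W^{1,2}.
\end{equation}
In particular $|\D u|$ is continuous and has isolated zeros. Moreover there are $\eps>0$ and $C<\infty$, depending only on $n$, such that $\|\Omega\|_{L^2(B_1)}\le\eps$ implies
\begin{equation}\label{epsreg}
\|\D^2u\|_{L^2(B_{1/2})}+\|\D u\|_{L^\infty(B_{1/2})}\le C\|\D u\|_{L^1(B_1)}.
\end{equation}
\end{theorem}

\begin{remark}
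\begin{itemize}
\item[1)] The theorem applies whenever $\Omega\cdot\D^\perp u=0$, since this makes $\phi$ holomorphic \cite[Section 4]{LS}.
\item[2)] It is false without a condition on $\phi$, see \cite{Sh1}. Lipschitz bounds under additional assumptions on the Hodge decomposition of the potential were obtained by Sharp \cite{Sh2}.
\item[3)] Although $|\D u|$ is continuous, $\D u$ need not be. There are surfaces with second fundamental form in $L^2$ and discontinuous tangent plane \cite{Toro}.
\end{itemize}
\end{remark}

From now on $\Sigma$ is a connected Riemann surface, and we consider triples $(u,\theta,H)$ with the following properties.
\begin{itemize}
\item[(A1)] $u\in W^{1,2}_{loc}(\Sigma,\R^n)$ is weakly conformal and not constant.
\item[(A2)] $\theta:\Sigma\to(0,\infty)$ is measurable, and $\theta,1/\theta\in L^\infty_{loc}$.
\item[(A3)] $H:\Sigma\to\R^n$ is measurable, $H\cdot\D u=0$ and $|H||\D u|\in L^2_{loc}$.
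\end{itemize}
A \emph{branched $W^{2,2}$-conformal immersion} is a weakly conformal map in $W^{2,2}_{loc}\cap W^{1,\infty}_{loc}$ which satisfies \eqref{factor} near every point, and whose second fundamental form $A$ is locally square integrable for the induced area $dv$.

\begin{cor}\label{cor}
If $u$ and $H$ satisfy \textup{(A1)}, \textup{(A3)} and \eqref{H}, then $u$ is a branched $W^{2,2}$-conformal immersion. If $\Sigma$ is closed, then
\[
\int_\Sigma|A|^2\,dv+4\pi\sum_{z\in\Sigma}k(z)=4\int_\Sigma|H|^2\,dv-4\pi\chi(\Sigma).
\]
\end{cor}

Next we allow a multiplicity which is merely measurable.

\begin{theorem}\label{weighted}
Let $(u,\theta,H)$ satisfy \textup{(A1)--(A3)} and, in the sense of distributions,
\begin{equation}\label{W}
\dv(\theta\D u)=\theta H|\D u|^2.
\end{equation}
Then $\theta$ is almost everywhere constant and $u$ is a branched $W^{2,2}$-conformal immersion.
\end{theorem}

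For $U\Subset\Sigma$, the image of $\frac12\theta|\D u|^2dz|_U$ under $u$ is the weight of a rectifiable $2$-varifold $V_U$. It has generalised mean curvature induced by $2H$, away from the image of the boundary, if
\begin{equation}\label{V}
\int_U\theta\,\D u\cdot\D(X\circ u)=-\int_U\theta\,H\cdot X(u)\,|\D u|^2
\quad\text{for all }X\in C_c^\infty(\R^n\setminus u(\de U),\R^n).
\end{equation}
As in \cite{PR}, we say that \eqref{V} holds for \emph{almost every domain} if it holds for $U=\{\rho>t\}$, for every $0\le\rho\in C_c^\infty(\Sigma)$ and almost every $t>0$. Note that $u|_{\de U}$ is continuous for almost every $t$.

\begin{theorem}\label{param}
Let $(u,\theta,H)$ satisfy \textup{(A1)--(A3)}, and let \eqref{V} hold for almost every domain. If $\Sigma$ is not closed, assume also that every point has a neighbourhood $D$ and a constant $M$ with
\begin{equation}\label{growth}
\int_{D\cap u^{-1}(\B_r(p))}|\D u|^2\le Mr^2\qquad\text{for all }p\in\R^n,\ r>0.
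\end{equation}
Then $\theta$ is almost everywhere constant, and $u$ is a branched $W^{2,2}$-conformal immersion which solves \eqref{H}.
\end{theorem}

Finally we state the result for varifolds without a given parametrisation.

\begin{theorem}\label{top}
Let $V$ be a rectifiable $2$-varifold in an open subset of $\R^n$, with multiplicity at least $1$ almost everywhere. Suppose that its first variation is given by a generalised mean curvature $2H\in L^2_{loc}(\|V\|)$ which is normal to $V$. If $S=\spt\|V\|$ is a connected topological surface without boundary, then the multiplicity of $V$ is constant. Moreover every point of $S$ has a neighbourhood in $S$ which is the homeomorphic image of a planar domain under a branched $W^{2,2}$-conformal immersion.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[1)] For integral varifolds the mean curvature is automatically normal \cite[5.8]{Brakke}.
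\item[2)] If $H=0$, the parametrisation is harmonic, so $S$ is a real analytic minimal surface outside a discrete set. The curve $z\mapsto(z^2,z^3)$ shows that this set may be non-empty.
\item[3)] Theorem \ref{top} covers continuous graphs of any codimension. For Lipschitz graphs with prescribed vertical mean curvature in $L^r$, $r>2$, where only outer variations are assumed, see Hirsch, Mooney and Tione \cite{HMT}.
\item[4)] The examples of \cite[6.1]{Brakke} show that the topological assumption cannot be dropped.
\end{itemize}
\end{remark}

\section{Supporting results}

\subsection{A critical $\db$-problem}
Let $\la a,b\ra=\sum a_i\bar b_i$ be the Hermitian product on $\C^n$. Step 1 below is a matrix form of the similarity principle; unique continuation for such systems is also proved in \cite{PZ}. The use of Wente's lemma in Step 3 follows \cite{MS,Helein}.

\begin{prop}\label{dbar}
There are $\eps>0$ and $C<\infty$, depending only on $n$, with the following property. Let $\|\omega\|_{L^2(B_1,\C^{n\times n})}\le\eps$, and let $0\not\equiv\alpha\in L^8(B_1,\C^n)$ satisfy
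\[
\db\alpha=\omega\alpha,\qquad\la\db\alpha,\alpha\ra=0.
\]
Then $\alpha\ne0$ almost everywhere, and the orthogonal projection $\Pi$ onto $\C\alpha$ belongs to $W^{1,2}_{loc}$. Near every $z_0$ we have $|\alpha|=|z-z_0|^ke^w$ with $w\in C^0\cap W^{1,2}$ and $\Delta w\in L^1$. Furthermore $\|\alpha\|_{L^\infty(B_{1/2})}\le C\|\alpha\|_{L^1(B_1)}$.
\end{prop}

\begin{proof}
\emph{Step 1: a gauge.} Extend $\omega$ by zero. The Cauchy transform $Tg=\frac1{\pi z}*g$ maps $L^{8/5}(\C)$ to $L^8(\C)$. Thus for small $\eps$ the equations
\[
G=I+T(\omega G),\qquad K=I-T(K\omega)
\]
can be solved by contraction in $L^8(B_1)$, and the solutions depend continuously on $\omega\in L^2$. They extend to elements of $W^{1,8/5}_{loc}(\C)$ which tend to $I$ at infinity. The product rule gives $\db(KG)=0$, so $KG=I$. In the same way $\xi=K\alpha$ is holomorphic in $B_1$. Hence $\alpha=G\xi$, and $\alpha\neq0$ almost everywhere.

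\emph{Step 2: the energy of $\Pi$.} Let $\xi_0$ be holomorphic and without zeros on a disc $D\subset B_1$. Put $\beta=G\xi_0$, and let $\Pi$ be the projection onto $\C\beta$. We claim that for $0\le\eta\in C_c^\infty(D)$
\begin{equation}\label{gauss}
\int\eta|\D\Pi|^2\le C\int\Big(\eta|\omega|^2+|\D\eta||\omega|+|\Delta\eta|\,\big|\log|\beta|\big|\Big).
\end{equation}
If $\omega$ is smooth, then $\beta$ is smooth and has no zeros. With $\Pi^\perp=I-\Pi$, differentiation gives
\begin{align*}
\de\db\log|\beta|^2&=\frac{|\Pi^\perp\de\beta|^2-|\Pi^\perp\db\beta|^2}{|\beta|^2}+2\operatorname{Re}\de\frac{\la\db\beta,\beta\ra}{|\beta|^2},\\
|\D\Pi|^2&=4\,\frac{|\Pi^\perp\de\beta|^2+|\Pi^\perp\db\beta|^2}{|\beta|^2}.
\end{align*}
Since $|\db\beta|\le|\omega||\beta|$, testing the first identity with $\eta$ proves \eqref{gauss}.

In general, approximate $\omega$ in $L^2$ by $\omega_j\in C_c^\infty(B_1)$. Along a subsequence, $\beta_j=G_j\xi_0\to\beta$ almost everywhere. The functions $|\beta_j|$ and $|\beta_j|^{-1}\le|K_j|/|\xi_0|$ are bounded in $L^8_{loc}(D)$. So $\log|\beta_j|\to\log|\beta|$ in $L^1_{loc}$, and \eqref{gauss} follows by lower semicontinuity.

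Near any point $\xi=(z-z_0)^m\xi_0$ with $\xi_0(z_0)\neq0$, and then $\C\alpha=\C\beta$ almost everywhere. Thus $\Pi\in W^{1,2}_{loc}(B_1)$.

\emph{Step 3: the modulus of $\alpha$.} Let $D\Subset B_1$ be a disc on which the energy of $\Pi$ is small. A complex line is an oriented plane in $\R^{2n}$. By H\'elein's lifting lemma \cite[Lemma 5.1.4]{Helein}, there is therefore $f\in W^{1,2}(D,\C^n)$ with $|f|=1$, $\C f=\C\alpha$ and $\|\D f\|_{L^2}\le C\|\D\Pi\|_{L^2}$.

Write $\alpha=gf$, where $g=\la\alpha,f\ra\in W^{1,8/5}(D)$. The orthogonality assumption says that
\[
0=\la\db\alpha,f\ra=\db g+g\la\db f,f\ra.
\]
Put $\psi=T(\chi_D\la\db f,f\ra)\in W^{1,2}(D)$. Then $e^\psi\in W^{1,t}(D)$ for every $t<2$, and $\varphi=e^\psi g$ is holomorphic. With $w_0=-\operatorname{Re}\psi$ and $f=a+ib$ we find
\begin{equation}\label{wente}
|\alpha|=|\varphi|e^{w_0},\qquad\Delta w_0=-4\operatorname{Re}\de\la\db f,f\ra=2(a_x\cdot b_y-a_y\cdot b_x).
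\end{equation}
By Wente's lemma \cite[Theorem 3.1.2]{Helein}, $w_0$ is continuous. On compact subsets of $D$ it is bounded in terms of $\|\D f\|_{L^2}$. Factoring out the zero of $\varphi$ at $z_0$ gives the asserted form of $|\alpha|$.

\emph{Step 4: the estimate.} Normalise so that $\|\alpha\|_{L^1(B_1)}=\eps$. We apply Steps 2 and 3 to $\tilde\alpha=(\alpha,1)\in\C^{n+1}$, with potential $\omega\oplus0$. Its holomorphic factor $(\xi,1)$ has no zeros, and $0\le\log|\tilde\alpha|\le|\alpha|$. By \eqref{gauss}, the energy of the corresponding projection on $B_{7/8}$ is at most $C\eps$.

So \eqref{wente} holds for $\tilde\alpha$ on $B_{7/8}$, with $|w_0|\le C$ on $B_{3/4}$. Hence $\|\varphi\|_{L^1(B_{3/4})}\le C$. The mean value property gives $|\tilde\alpha|\le C$ on $B_{1/2}$.
\end{proof}

\subsection{Continuity and order of vanishing}
In the rest of this section, and in section 5, $(u,\theta,H)$ satisfies (A1)--(A3) on a planar domain, with $1\le\theta\le\Lambda$. Constants may depend on $n$ and $\Lambda$. We write
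\[
F=\theta H|\D u|^2,\qquad h(z,r)^2=\int_{B_r(z)}|H|^2|\D u|^2.
\]
The quantity $h$ is invariant under dilations of the domain and of the target. Equation \eqref{W} may be tested with maps in $W^{1,2}_0\cap L^\infty$, so it implies \eqref{V} on almost every disc with a given centre.

We use Simon's monotonicity inequality \cite[Section 1]{Simon}. If a rectifiable $2$-varifold has normal generalised mean curvature $2H$ in $\B_\rho(p)$, then for $0<\sigma\le\rho$
\begin{equation}\label{mono}
\sigma^{-2}\|V\|(\B_\sigma(p))\le C\rho^{-2}\|V\|(\B_\rho(p))+C\int_{\B_\rho(p)}|H|^2\,d\|V\|.
\end{equation}

\begin{lemma}\label{cont}
There are $\eps_0>0$ and $q>2$ with the following property. If \eqref{V} holds on almost every disc centred at $z$, and $h(z,2r)\le\eps_0$, then
\begin{equation}\label{osc}
\osc_{B_r(z)}u\le C\|\D u\|_{L^2(B_{2r}(z))}.
\end{equation}
In particular $u$ is continuous in the settings of Theorems \ref{weighted} and \ref{param}. If \eqref{W} holds on $B_2$, $h(0,2)\le\eps_0$ and $1/s=1/2+1/q$, then
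\begin{equation}\label{Lq}
\|\D u\|_{L^q(B_1)}\le C\|\D u\|_{L^2(B_2)},\qquad\|F\|_{L^s(B_1)}\le Ch(0,2)\|\D u\|_{L^2(B_2)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $E=\|\D u\|_{L^2(B_{2r}(z))}$. Choose $D=B_\rho(z)$, $r<\rho<2r$, such that \eqref{V} holds on $D$ and $\Gamma=u(\de D)$ has diameter at most $CE$. At almost every point $p$ of $V_D$ the density is at least $1$. Apply \eqref{mono} with radius $\dist(p,\Gamma)$ and let $\sigma\to0$. For small $\eps_0$ this gives $\dist(p,\Gamma)\le C_0E$. So $(\dist(u,\Gamma)-C_0E)_+\in W_0^{1,2}(D)$ has zero gradient and therefore vanishes. This proves \eqref{osc}.

Now test \eqref{W} with $\eta^2(u-\fint_{B_{2r}}u)$, where $\eta$ is a cut-off function for $B_r\subset B_{2r}$ and $B_{4r}$ is any disc in $B_2$. The Sobolev--Poincar\'e inequality and \eqref{osc} give
\[
\fint_{B_r}|\D u|^2\le C\Big(\fint_{B_{4r}}|\D u|\Big)^2+C\eps_0\fint_{B_{4r}}|\D u|^2.
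\]
For small $\eps_0$, Gehring's lemma \cite[Chapter V, Proposition 1.1]{Gia} yields the first bound in \eqref{Lq}. The second follows from H\"older's inequality.
\end{proof}

Where $\D u\ne0$, a superscript $\perp$ denotes the component normal to the image of $\D u$. By conformality,
\begin{equation}\label{perp}
|u^\perp|^2|\D u|^2=|u|^2|\D u|^2-2|u\cdot\D u|^2.
\end{equation}

\begin{lemma}\label{vanish}
Let $u$ solve \eqref{W}. Let $D$ be a disc compactly contained in the domain, $p\in\R^n$ and $z\in D$. There are constants $c,C>0$, now depending also on these data and on the solution, such that for small $\delta$ and $r$
\begin{gather}
\int_{D\cap\{|u-p|<\delta\}}|\D u|^2\le C\delta^2,\qquad\int_D\frac{|(u-p)^\perp|^2}{|u-p|^4}|\D u|^2<\infty,\label{dens}\\
\int_{B_r(z)}|\D u|^2\ge cr^C.\label{order}
\end{gather}
\end{lemma}

\begin{proof}
We may take $p=0$. Suppose first that $u$ is not constant on $D$. Fix a disc $U\Subset D$ on which $|u|$ is bounded below, and a slightly larger disc $D'\Supset D$. Put $m=(|u|^2+\delta^2)^{1/2}$ and $v=\log m$. By \eqref{W}, \eqref{perp} and the normality of $H$,
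\begin{equation}\label{log}
\begin{split}
\dv(\theta\D v)&=\theta|\D u|^2\Big(\frac{\delta^2+|u^\perp|^2}{m^4}+\frac{H\cdot u^\perp}{m^2}\Big)\\
&\ge\frac\theta2|\D u|^2\Big(\frac{\delta^2+|u^\perp|^2}{m^4}-|H|^2\Big).
\end{split}
\end{equation}
Let $\zeta\in W_0^{1,2}(D')$ solve $-\dv(\theta\D\zeta)=\chi_U$. It is bounded, continuous and positive. Let $\tilde v$ solve $\dv(\theta\D\tilde v)=0$ with the boundary values of $v$ on $\de D'$. By the maximum principle,
\[
-\int_{D'}\theta\D v\cdot\D\zeta=\int_U(\tilde v-v)\le C
\]
uniformly in $\delta\le1$. Testing \eqref{log} with $\zeta$ now gives \eqref{dens}.

Summing the first bound in \eqref{dens} over dyadic scales gives $\int_D|\D v|^2\le C\log(2/\delta)$. Take $p=u(z)=0$, and let $\delta\in(0,1)$ satisfy $\delta\geq\osc_{B_r(z)}u$. Poincar\'e's inequality on dyadic discs shows that
\[
\log\frac1\delta-C\le\fint_Uv-\fint_{B_r(z)}v\le C\Big(\log\frac2r\Big)^{1/2}\Big(\log\frac2\delta\Big)^{1/2}.
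\]
Hence $\osc_{B_r(z)}u\ge cr^C$, and \eqref{order} follows from \eqref{osc}.

In particular, a solution which is constant on an open subset of $D$ is constant on $D$. The domain is connected and $u$ is not constant, so our initial assumption always holds.
\end{proof}

\subsection{A Caccioppoli inequality and compactness}
We need the following form of the Rad\'o--Kneser--Choquet theorem, due to Alessandrini and Nesi \cite{AN} and to Bauman, Marini and Nesi \cite{BMN}. \emph{Let $\Phi\in W^{1,2}(B_\rho,\R^2)$ solve $\dv(\theta\D\Phi)=0$ and equal the identity on $\de B_\rho$. Then $\det\D\Phi\ge0$ almost everywhere.} The classical version of this theorem is used for a related purpose in \cite{PR2}.

\begin{lemma}\label{cacc}
Let $u$ solve \eqref{W} on $B_2$ with $h=h(0,2)\le\eps_0$. For every affine map $\ell:\R^2\to\R^n$,
\begin{align}
\|\D(u-\ell)\|_{L^2(B_{1/8})}&\le C\|u-\ell\|_{L^\infty(B_1)}+Ch\|\D u\|_{L^2(B_2)},\label{c1}\\
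\|\D(u-\ell)\|_{L^2(B_{1/8})}&\le C\|\D(u-\ell)\|_{L^1(B_1)}+Ch\|\D u\|_{L^2(B_2)}.\label{c2}
\end{align}
\end{lemma}

\begin{proof}
After a rigid motion we may write $\R^n=\C\times\R^{n-2}$, $u=(f,g)$ and $\ell=(\ell_1,0)$, with $\det\D\ell_1\ge0$. Conformality reads $\de f\,\overline{\db f}=-\de g\cdot\de g$, and so
\begin{equation}\label{conf}
|\de f||\db f|\le|\de g|^2.
\end{equation}
Let $\frac12<\rho<1$, take $\Phi$ as above, and put $b=\ell_1\circ\Phi$ and $y=u-(b,0)$. Then $\dv(\theta\D y)=F$ in $B_\rho$, and $y=u-\ell$ on $\de B_\rho$. Since $s>1$, the maximum principle and the usual Caccioppoli inequality give
\[
\|\D y\|_{L^2(B_{1/4})}\le C\|u-\ell\|_{L^\infty(\de B_\rho)}+C\|F\|_{L^s(B_1)}.
\]
The Jacobian of $b$ is non-negative, that is, $|\db b|\le|\de b|$. Therefore $|\db f|\le|\de f|+|\D y|$. Together with \eqref{conf} this implies
\[
|\db f|\le\min\{|\de f|,|\db f|\}+|\D y|\le2|\D y|.
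\]
Integration against a cut-off function bounds the constant $\db\ell_1$ by a multiple of $\|\db f\|_{L^2(B_{1/4})}+\|f-\ell_1\|_{L^2(B_{1/4})}$. We apply the interior $L^2$-estimate for $\db$ to $f-\ell_1$, and use $|\D g|\le|\D y|$, to obtain
\[
\|\D(u-\ell)\|_{L^2(B_{1/8})}\le C\big(\|u-\ell\|_{L^\infty(\de B_\rho)}+\|u-\ell\|_{L^2(B_1)}+\|F\|_{L^s(B_1)}\big).
\]
With \eqref{Lq} this gives \eqref{c1}.

For \eqref{c2}, add a constant to $\ell$ so that $u-\ell$ has mean zero on $B_1$. Choose $\rho$ with $\|u-\ell\|_{W^{1,1}(\de B_\rho)}\le C\|u-\ell\|_{W^{1,1}(B_1)}$, and use the Sobolev--Poincar\'e inequality.
\end{proof}

\begin{lemma}\label{comp}
Let $(u_j,\theta_j,H_j)$ solve \eqref{W} on $B_4$, with $1\le\theta_j\le\Lambda$, $u_j(0)=0$, $\|\D u_j\|_{L^2(B_4)}$ bounded and $h_j(0,4)\to0$. Then a subsequence converges locally uniformly, and strongly in $W^{1,2}_{loc}$, to a weakly conformal map $v$. This map solves $\dv(\theta_\infty\D v)=0$ for some $1\le\theta_\infty\le\Lambda$.
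\end{lemma}

\begin{proof}
By \eqref{Lq} we may assume that $u_j\to v$ locally uniformly and weakly in $W^{1,q}_{loc}$. We may also assume that $|\D u_j-\D v|^2\rightharpoonup\mu$ in $L^{q/2}_{loc}$.

Since $q>2$, almost every $z$ is a point of differentiability of $v$ and a Lebesgue point of $\mu$ and of $\D v\in L^2$. Let $\ell$ be the first order Taylor polynomial of $v$ at such a point. Rescaling \eqref{c1} and letting $j\to\infty$ gives
\[
\int_{B_{r/8}(z)}\mu\le C\|v-\ell\|_{L^\infty(B_r(z))}^2+C\int_{B_r(z)}|\D(v-\ell)|^2=o(r^2).
\]
Thus $\mu=0$ and the convergence is strong. Conformality and the equation pass to the limit, with $\theta_\infty$ a weak$^*$ limit of $\theta_j$.
\end{proof}

\section{Proof of the Lipschitz and $W^{2,2}$ estimates}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Theorem 1.1]{ST}, $u\in W^{2,p}_{loc}$ for all $p<2$. So $\alpha=\de u$ belongs to $L^8_{loc}$. Since $|\db\alpha|\le C|\Omega||\alpha|$, we can write $\db\alpha=\omega\alpha$ with $|\omega|\le C|\Omega|$.

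The product rule gives $0=\db\phi=2\Delta u\cdot\alpha$. As $\Delta u$ is real, also $\Delta u\cdot\bar\alpha=0$, which means that $\la\db\alpha,\alpha\ra=0$.

Proposition \ref{dbar} therefore applies, after rescaling, on every sufficiently small disc on which $\alpha\not\equiv0$. By connectedness, $\alpha$ does not vanish identically on any disc. We obtain \eqref{factor}, and in particular $\D u\in L^\infty_{loc}$. Then $\Delta u\in L^2_{loc}$, so $u\in W^{2,2}_{loc}$.

If $\|\Omega\|_{L^2(B_1)}$ is small, the last assertion of the proposition and a covering argument give $\|\D u\|_{L^\infty(B_{3/4})}\le C\|\D u\|_{L^1(B_1)}$. The interior $L^2$-estimate for the Laplacian completes the proof of \eqref{epsreg}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In a conformal chart, \eqref{H} is of the form \eqref{omega} with $\Omega^i_j=H^j\,du^i-H^i\,du^j$. So Theorem \ref{main} applies. Since $\alpha\cdot\alpha=0$, the projection onto the tangent plane is $\Pi+\bar\Pi$. It lies in $W^{1,2}_{loc}$ by Proposition \ref{dbar}, and hence $A\in L^2_{loc}(dv)$.

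Away from the branch points, $u$ is a $W^{2,2}$-conformal immersion. Its Gauss curvature $K$ therefore satisfies the Liouville equation $-\Delta\log|\D u|\,dz=K\,dv$ there, see \cite{KL}. Since $\Delta w\in L^1$ in \eqref{factor}, the branch points contribute exactly the masses $2\pi k$ to $\Delta\log|\D u|$. On a closed surface we get $\int K\,dv=2\pi(\chi(\Sigma)+\sum k)$. It remains to insert the Gauss equation $|A|^2=4|H|^2-2K$.
\end{proof}

\section{Constancy of the multiplicity}
In this section $u$ solves \eqref{W}. We measure the distance of $u$ from an affine map by the excess
\[
e(z,r)^2=\frac{\int_{B_r(z)}|\D u-(\D u)_{B_r(z)}|^2}{\int_{B_r(z)}|\D u|^2},
\]
where $(\D u)_{B_r(z)}$ is the mean value. The denominator is positive by \eqref{order}. The next proof combines a Caccioppoli inequality with harmonic approximation, in the manner of Evans \cite{Evans}. The estimate \eqref{quad} is a relative of Allard's strong constancy lemma \cite{Allard2}.

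\begin{lemma}\label{flat}
There is $\eps_1>0$ such that, if $e(z_0,r_0)\le\eps_1$ and $h(z_0,r_0)\le\eps_1$, then $\theta$ is almost everywhere constant on $B_{r_0/2}(z_0)$.
\end{lemma}

\begin{proof}
\emph{Step 1: linearisation.} Consider a solution on $B_2$ for which $e=e(0,2)$ and $h=h(0,2)$ are small. Choose a suitable value of $\D u$ as reference matrix, and apply a similarity of $\R^n$. Then $u=(f,g)\in\C\times\R^{n-2}$, and with $\ell(z)=(z,0)$ and $Y=\D(u-\ell)$ we have
\[
\|Y\|_{L^2(B_2)}\le Ce.
\]
Split $F=(F_1,F_2)$ and $H=(H_1,H_2)$ in the same way. By \eqref{Lq}, $\|F\|_{W^{-1,2}(B_1)}\le Ch$.

Identifying $\C$ with $\R^2$, the first component of \eqref{W} becomes
\begin{equation}\label{tang}
\D\theta=F_1-\dv(\theta\D(f-z)).
\end{equation}
Let $\bar\theta$ be the mean of $\theta$ on $B_1$. Ne\v{c}as' inequality $\|\theta-\bar\theta\|_{L^2}\le C\|\D\theta\|_{W^{-1,2}}$ gives
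\begin{equation}\label{theta}
\|\theta-\bar\theta\|_{L^2(B_1)}\le C(e+h).
\end{equation}
We always have $|\db f|\le|Y|$. Where $|Y|\le\frac12$ we have $|\de f|\ge\frac12$, so \eqref{conf} implies
\begin{equation}\label{dbf}
|\db f|\le2\min\{|Y|,|Y|^2\}.
\end{equation}
From $H\cdot\D u=0$ we get $|H_1|\le|H|\min\{1,|Y|\}$. Hence $|F_1|\le C|H||\D u||Y|$ and $\|F_1\|_{L^1}\le Ceh$.

Now rewrite \eqref{tang} as
\[
\D\theta=F_1-4\bar\theta\,\de\db f-\dv\big((\theta-\bar\theta)\D(f-z)\big).
\]
By \eqref{theta} and \eqref{dbf} every term on the right is quadratic, and we obtain
\begin{equation}\label{quad}
\Big|\int\theta\,\D\eta\Big|\le C(e^2+h^2)\|\eta\|_{C^1}\qquad\text{for all }\eta\in C^1_c(B_1).
\end{equation}

\emph{Step 2: decay of the excess.} We have
\[
\Delta f=4\de\db f,\qquad\bar\theta\Delta g=F_2-\dv\big((\theta-\bar\theta)\D g\big).
\]
By \eqref{dbf}, $\|\db f\|_{L^{4/3}}\le Ce^{3/2}$. Since $\theta$ is bounded, \eqref{theta} gives
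\[
\|(\theta-\bar\theta)\D g\|_{L^{4/3}(B_1)}\le\|\theta-\bar\theta\|_{L^4(B_1)}\|Y\|_{L^2}\le C(e+h)^{1/2}e.
\]
By $L^p$-theory, $u-\ell=u_1+u_2$ on $B_1$, where $u_1$ is harmonic and
\[
\|\D u_2\|_{L^{4/3}}\le C(e^{3/2}+h),\qquad\|\D u_1\|_{L^1}\le C(e+h).
\]
Let $L=\D\ell+\D u_1(0)$. For $\tau<\frac1{16}$ we conclude that
\[
\fint_{B_{8\tau}}|\D u-L|\le C\tau e+C_\tau(e^{3/2}+h).
\]
By \eqref{c2}, rescaled to $B_{16\tau}$, the same bound holds for $(\fint_{B_\tau}|\D u-L|^2)^{1/2}$. Moreover $\fint_{B_\tau}|\D u|^2\ge1$ if $e$ is small in terms of $\tau$.

We first fix $\kappa=\tau/2$ small, and then $\delta>0$ small. After rescaling we have shown that
\begin{equation}\label{decay}
e(z,\kappa r)\le\kappa^{3/4}e(z,r)+C\,h(z,r)\qquad\text{whenever }e(z,r),\,h(z,r)\le\delta.
\end{equation}

\emph{Step 3: conclusion.} Take $z_0=0$ and $r_0=1$, and put $r_k=\kappa^k/2$ for $k\geq1$. For $z\in B_{1/2}$ we have $e(z,\frac12)\le C\eps_1$. If $\eps_1$ is small, \eqref{decay} shows by induction that $e(z,r_k)\le\delta$ for all $k$.

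By Fubini's theorem, $\|h(\cdot,r)\|_{L^2(B_{1/2})}\le Cr$ for $r\le\frac12$. Taking $L^2$-norms in \eqref{decay} and iterating, we get
\[
\|e(\cdot,r_k)\|_{L^2(B_{1/2})}\le Cr_k^{3/4}.
\]
Let $\eta_r$ be a standard mollifier supported in $B_{r/2}$. The rescaled form of \eqref{quad} gives
\[
\int_{B_{1/2}}|\D(\theta*\eta_{r_k})|\le\frac C{r_k}\int_{B_{1/2}}\big(e(z,r_k)^2+h(z,r_k)^2\big)\,dz\le Cr_k^{1/2}.
\]
The right-hand side tends to zero, so $\D\theta=0$ in $B_{1/2}$.
\end{proof}

We next identify the tangent maps. For the facts on planar quasiregular maps used below, see \cite{AIM}.

\begin{lemma}\label{cone}
Let $v$ be a non-constant weakly conformal solution of $\dv(\theta\D v)=0$ on $B_3$, with $|v|^2|\D v|^2=2|v\cdot\D v|^2$ almost everywhere. Then $v$ is harmonic in $B_2$.
\end{lemma}

\begin{proof}
On the open set $\{v\ne0\}$ write $v=e^s\gamma$ with $|\gamma|=1$. The equality in \eqref{log}, with $\delta=0$, shows that $\dv(\theta\D s)=0$. Conformality and the hypothesis give
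\[
\de_i\gamma\cdot\de_j\gamma=|\D s|^2\delta_{ij}-\de_is\,\de_js.
\]
Thus $\D s\cdot\D\gamma=0$ and $|\D\gamma|=|\D s|$. By \eqref{order}, $s$ is not constant on any disc.

Define $t$ locally by $\D t=\theta\D^\perp s$. Then $s+it$ is a non-constant quasiregular map. Outside a discrete set, $(s,t)$ is therefore a local quasiconformal coordinate system. In these coordinates $\gamma_s=0$ and $|\gamma_t|=1/\theta$. So $\gamma$ and $\theta$ are locally functions of $t$ alone.

The equation becomes $v_{ss}+(\theta^2v_t)_t=0$, that is, $(\theta^2\gamma')'=-\gamma$. Hence $\theta^2\gamma'$ is Lipschitz, its length is $\theta$, and
\[
(\theta^2)'=-2\theta^2\gamma\cdot\gamma'=0.
\]
A discrete set does not locally disconnect the plane, so $\theta$ is locally constant on $\{v\ne0\}$.

Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\chi_\delta=\chi(|v|/\delta)$. By \eqref{dens} and the Cauchy--Schwarz inequality,
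\[
\int_{B_2}|\D(\theta\chi_\delta)|\le C\,|B_2\cap\{0<|v|<2\delta\}|^{1/2}\to0\qquad\text{as }\delta\to0.
\]
So $\theta\chi_{\{v\ne0\}}$ is constant on $B_2$. The constant is not zero, and therefore $\theta$ is constant on $B_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted}]
Let $R\subset\Sigma$ be the open set of points near which $\theta$ is almost everywhere constant. We claim that each $z_0\in\Sigma$ is the centre of arbitrarily small coordinate circles contained in $R$.

We may assume that $z_0=0$, $u(0)=0$ and $1\le\theta\le\Lambda$. Put $E(r)=\int_{B_r}|\D u|^2$. By \eqref{order} there are $r_j\to0$ with $E(4r_j)\le CE(r_j)$. Lemma \ref{comp} applies to
\[
u_j(z)=E(r_j)^{-1/2}u(r_jz).
\]
It gives a limit $v$ with $\int_{B_1}|\D v|^2=1$.

The second integral in \eqref{dens} is scale invariant, and its value over $B_{3r_j}$ tends to zero. The maps $u_j$ are uniformly bounded on $B_3$, so $\int_{B_3}|u_j^\perp|^2|\D u_j|^2\to0$. By \eqref{perp} and strong convergence, $v$ satisfies the hypothesis of Lemma \ref{cone}.

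Hence $v$ is harmonic in $B_2$, and we can choose $0<\rho<1$ with $\D v\ne0$ on $\de B_\rho$. For a small fixed $\sigma$, the excess of $v$ on $B_\sigma(z)$ is less than $\eps_1/2$ for all $z\in\de B_\rho$. For large $j$, Lemma \ref{flat} applies to $u_j$ on all these discs. Thus $\de B_{\rho r_j}\subset R$, which proves the claim.

It follows that $\Sigma\setminus R$ is closed and totally disconnected. Such a set does not separate a connected surface. So $\theta$ equals a single constant $\theta_0$ almost everywhere on $R$.

By Lemma \ref{flat}, $R$ contains every $L^2$-Lebesgue point of $\D u$ at which $\D u\neq0$. Therefore $\theta=\theta_0$ almost everywhere on $\{\D u\ne0\}$, and \eqref{W} reduces to \eqref{H}. Corollary \ref{cor} gives the regularity of $u$. It also shows that $\D u\ne0$ almost everywhere, so $\theta=\theta_0$ almost everywhere on $\Sigma$.
\end{proof}

\section{The equation for varifolds}
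We now derive \eqref{W} from \eqref{V}. The estimate \eqref{diam} below is the usual comparison of diameter, capacity and measure from the theory of quasiregular maps, see \cite[Lemma 5.9]{MRV}.

\begin{proof}[Proof of Theorem \ref{param}]
If $\Sigma$ is closed, then \eqref{V} holds for $U=\Sigma$, and \eqref{growth} follows from \eqref{mono}. By Lemma \ref{cont}, $u$ is continuous. In view of Theorem \ref{weighted}, it suffices to prove \eqref{W} on each coordinate disc $B\Subset\Sigma$ on which \eqref{growth} holds. We may assume that $u$ is not constant on $B$. Constants may now depend on $M$.

\emph{Step 1: the fibres are totally disconnected.} Suppose that $u\equiv p$ on a continuum $\Gamma\subset B$ with more than one point. Let $\eta\in C_c^\infty(\B_2)$ equal $1$ on $\B_1$, and put $\psi_r=\eta((u-p)/r)$. By \eqref{growth},
\[
\int_B|\D\psi_r|\le C\,|B\cap\{0<|u-p|<2r\}|^{1/2}\to0\qquad\text{as }r\to0.
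\]
Along a subsequence, the variation of $\psi_r$ tends to zero on almost every chord of $B$ in a fixed direction. For a suitable direction, a set of chords of positive measure meets $\Gamma$. So $u^{-1}(p)\cap B$ has positive measure. Its characteristic function is the limit of $\psi_r$, and so has zero gradient. Thus $u\equiv p$ on $B$, a contradiction.

Fix $\varphi\in C_c^\infty(B,\R^n)$. Consider the components of the sets $B\cap u^{-1}(\B_{2r}(p))$, $p\in\R^n$, which meet $\spt\varphi$. Their diameters tend to zero uniformly as $r\to0$. Otherwise a Hausdorff limit of arcs in them would be a continuum $\Gamma$ as above. In particular, for small $r$ they are compactly contained in $B$.

\emph{Step 2: approximation of $\varphi$.} Take a partition of unity $\eta_i\in C_c^\infty(\B_r(p_i))$ on $\R^n$ with $|\D\eta_i|\le C/r$, such that the balls $\B_{2r}(p_i)$ have bounded overlap. Let $U$ run through the components of $B\cap u^{-1}(\B_r(p_i))$. Choose $z_U\in U$ and define
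\[
\varphi_r=\sum_{i}\sum_U\varphi(z_U)\,\chi_U\,\eta_i(u).
\]
By compactness only finitely many terms are non-zero, and each of these has compact support in its $U\Subset B$.

The weak form of \eqref{W} holds for each such term. Indeed, choose $0\le\rho\in C_c^\infty(U)$ equal to $1$ on $U\cap u^{-1}(\spt\eta_i)$, and apply \eqref{V} on $\{\rho>t\}$ with $X=\varphi(z_U)\eta_i$. Therefore
\begin{equation}\label{test}
\int\theta\D u\cdot\D\varphi_r=-\int\theta H\cdot\varphi_r\,|\D u|^2.
\end{equation}

By Step 1, $\varphi_r\to\varphi$ uniformly. Since $\sum_i\D\eta_i=0$, we have
\[
\D\varphi_r=\sum_i\sum_U(\varphi(z_U)-\varphi)\,\chi_U\,\D(\eta_i\circ u),
\]
and only those $U$ which meet $\spt\varphi$ contribute.

Such a $U$ lies in a component $U'\Subset B$ of $B\cap u^{-1}(\B_{2r}(p_i))$. The function $\psi=\chi_{U'}\,\eta((u-p_i)/r)$ is continuous, has compact support and equals $1$ on the connected set $U$. Integration along parallel lines and \eqref{growth} give
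\begin{equation}\label{diam}
\diam U\le\int|\D\psi|\le|U'|^{1/2}\|\D\psi\|_{L^2}\le C|U'|^{1/2}.
\end{equation}
Using \eqref{growth} once more, and the bounded overlap, we get
\begin{align*}
\int|\D\varphi_r|^2&\le\frac{C\|\D\varphi\|_\infty^2}{r^2}\sum_i\sum_{U'}|U'|\sum_{U\subset U'}\int_U|\D u|^2\\
&\le C\|\D\varphi\|_\infty^2\sum_i\sum_{U'}|U'|\le C\|\D\varphi\|_\infty^2\,|B|.
\end{align*}
So $\varphi_r\rightharpoonup\varphi$ in $W^{1,2}$. Letting $r\to0$ in \eqref{test} proves \eqref{W}.
\end{proof}

For the last proof we use Rajala's uniformisation theorem \cite[Theorems 1.4 and 1.6]{Rajala}, together with Williams' analytic description of quasiconformality \cite[Theorem 1.1]{Williams}. For subsets of Euclidean space they give the following statement.

\emph{Let $Z\subset\R^n$ be homeomorphic to $\R^2$, with $\Hm^2(Z\cap\B_r(p))\le Cr^2$ for all $p\in Z$ and $r>0$. Then there are a domain $\Sigma\subset\C$ and a homeomorphism $u\in W^{1,2}_{loc}(\Sigma,\R^n)$ onto $Z$ such that $|\D u|^2\le C'\,d\nu/dz$ almost everywhere, where $\nu(E)=\Hm^2(u(E))$.}

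\begin{proof}[Proof of Theorem \ref{top}]
By \eqref{mono} and the lower bound for the multiplicity, we have
\[
cr^2\le\|V\|(\B_r(p))\le Cr^2
\]
for small $r$, locally uniformly in $p\in S$. Hence $\|V\|=\Theta\Hm^2|_S$ with $\Theta\ge1$ locally bounded.

Let $Z\Subset S$ be an open topological disc around a given point, so small that $W=\int_Z|H|^2d\|V\|$ is small. Let $u:\Sigma\to Z$ be the homeomorphism provided by the statement above. We first show that $\nu$ is absolutely continuous.

Let $D\Subset\Sigma$ be a disc. The set $u(D)$ is open and closed in $S\setminus u(\de D)$. So the restriction $V'$ of $V$ to $u(D)$ has generalised mean curvature $2H$ in $\R^n\setminus u(\de D)$. Let $m$ be its mass. Put $d=\diam u(\de D)$, fix $p\in u(\de D)$, and let $R=\max_{\bar D}|u-p|$.

Suppose that $R\ge4d$. Applying \eqref{mono} at points of density at least $1$ near a farthest point gives $m\ge cR^2$. On the other hand, test the first variation of $V'$ with $\chi(|x-p|/2d)(x-p)$, where $\chi$ is non-decreasing, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. This gives
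\[
m\le Cd^2+R\,(Wm)^{1/2}.
\]
Hence $cR^2\le m\le Cd^2+WR^2$. Since $W$ is small, we have $R\le Cd$ in all cases.

Choosing a good circle between the radii $r$ and $2r$, we deduce that
\[
\nu(B_r(z))\le C(\osc_{B_r(z)}u)^2\le C\int_{B_{2r}(z)}|\D u|^2
\]
whenever $B_{2r}(z)\Subset\Sigma$. Summing over fine grids shows that $\nu\le C|\D u|^2dz$. By the area formula, $\nu=J_u\,dz$, where $J_u$ is the area element of $u$.

Thus $|\D u|^2\le C'J_u$. By the measurable Riemann mapping theorem \cite{AIM}, we may precompose $u$ with a quasiconformal homeomorphism so that it becomes weakly conformal. This preserves $W^{1,2}_{loc}$ and the absolute continuity of $\nu$.

Now use $\theta=\Theta\circ u$ and $H\circ u$ where $\D u\ne0$, and the values $1$ and $0$ elsewhere. Then (A1)--(A3) and \eqref{growth} hold. For $U\Subset\Sigma$ the varifold $V_U$ is the restriction of $V$ to $u(U)$, which is open and closed in $S\setminus u(\de U)$. So \eqref{V} holds as well.

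By Theorem \ref{param}, $u$ is a branched $W^{2,2}$-conformal immersion and $\Theta$ is constant on $Z$. Since $S$ is connected, the theorem follows.
\end{proof}

\end{document}
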